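\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SAW}{\mathrm{SAW}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{The endpoint of self-avoiding walk is polynomially delocalized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $d\ge 3$ and for every $n$, the uniform self-avoiding walk of length $n$ on $\Z^d$ ends at any site $x$ with probability at most $Cn^{-(d-2)/(2d-3)}$, where $C$ depends on neither $n$ nor $x$. The end-to-end distance is therefore at least a power of $n$ with probability tending to one. On $\Z^3$, any power below $1/9$ is admissible. For the walk of random length, we obtain any power below $(d-1)/d^2$, in every dimension $d\ge2$. The proofs slide two walks into contact and exchange their tails, an operation that can be undone once the endpoint is known.
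\end{abstract}

\maketitle

\section{Introduction}

A walk that may not revisit a site should travel further than one that may. Duminil-Copin and Hammond \cite{DH}, having shown that self-avoiding walk does not move at positive speed, asked for bounds in the opposite direction. These are hard to obtain. A walk of length $n$ in $\Z^d$ must go to distance of order $n^{1/d}$ at some time, but it is difficult to show that it does not then come back. This article proves that the endpoint is typically at a polynomial distance from the origin.

\subsection{The model and the results}
A \emph{walk} of length $|\gamma|=n$ is a sequence $\gamma=(\gamma_0,\dots,\gamma_n)$ in $\Z^d$ whose consecutive terms are nearest neighbours. It is \emph{self-avoiding} if its terms are distinct. We write $\SAW_n$ for the set of self-avoiding walks of length $n$ with $\gamma_0=0$, and $\SAW_n(x)$ for the subset of those that end at $x$. The cardinalities of these sets are $c_n$ and $c_n(x)$. The uniform law on $\SAW_n$ is $\PP_n$, and $\norm{\cdot}$ is the Euclidean norm. Set
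$$
\kappa=\kappa(d)=\frac{d-2}{2d-3}\,,
$$
so that $\kappa(3)=1/3$ and $\kappa(4)=2/5$.

\begin{theorem}\label{thm:main}
Let $d\ge3$. There is a constant $C=C(d)$ such that, for all $n\ge1$ and all $x\in\Z^d$,
$$
\PP_n(\gamma_n=x)\le \frac{C}{n^{\kappa}+\norm{x}}\,.
$$
\end{theorem}

Because the bound is uniform in $x$, it may be summed over a large ball.

\begin{corollary}\label{cor:main}
Let $d\ge3$. For all $n\ge1$ and $r\ge1$,
$$
\PP_n\big(\norm{\gamma_n}\le r\big)\le C r^d n^{-\kappa}.
$$
In particular, $\PP_n\big(\norm{\gamma_n}>n^a\big)\to1$ for each $a<\kappa/d$.
\end{corollary}

\subsection{Walks of random length}
The exponent improves, and the planar case is included, if the length is allowed to vary. Let $\mu=\lim c_n^{1/n}$ be the connective constant. For $0<z<1/\mu$, put $\chi(z)=\sum_{n\ge0}c_nz^n$. Let $\QQ_z$ give probability $z^{|\gamma|}/\chi(z)$ to each finite self-avoiding walk $\gamma$ from the origin.

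\begin{theorem}\label{thm:geom}
Let $d\ge2$. For all $0<z<1/\mu$ and $x\in\Z^d$,
$$
\sum_{n\ge0}(n+1)^{1-1/d}\,c_n(x)\,z^n\le z^{-2}\chi(z)\,.
$$
\end{theorem}

\begin{corollary}\label{cor:geom}
Let $d\ge2$ and $0<a<(d-1)/d^2$. Then
$$
\QQ_z\big(\norm{\gamma_{|\gamma|}}>|\gamma|^a\big)\longrightarrow1\qquad\text{as }z\nearrow1/\mu\,.
$$
\end{corollary}

\subsection{Earlier work on the displacement}
It is conjectured that $\norm{\gamma_n}$ is typically $n^{\nu+o(1)}$, with $\nu=3/4$ for $d=2$, $\nu\approx0.588$ for $d=3$, and $\nu=1/2$ for $d\ge4$; see \cite{MS}. For $d\ge5$, Hara and Slade \cite{HS} proved diffusive behaviour by the lace expansion, so the interest of our results lies in the lower dimensions. The upper bound $o(n)$ of \cite{DH} has been made quantitative by Arik\"ok, Panagiotis, Pischke and Powell \cite{APPP}. For recent progress on the square lattice, see \cite{Lu}.

Two results are close to ours. Madras \cite{Ma14} proved that the mean of $\norm{\gamma_n}^2$ is at least a constant times $n^{4/(3d)}$. This exceeds what Corollary~\ref{cor:main} gives for the mean. However, a moment can be large on account of a small minority of walks, so that his bound does not control a typical one.

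Duminil-Copin, Glazman, Hammond and Manolescu \cite{DGHM} proved that $\sup_x\PP_n(\gamma_n=x)\to0$, and hence that $\norm{\gamma_n}\to\infty$ in probability. When $x$ is a neighbour of the origin, they obtained the rate $n^{-1/4+o(1)}$. Hammond \cite{Ha} improved this closing estimate in the plane. Theorem~\ref{thm:main} supplies a polynomial rate that holds for all $x$ at once. To our knowledge, no polynomial lower bound on the typical end-to-end distance was available in dimensions three and four.

Our argument draws on several known ideas. Cutting a walk at an extremal vertex and unfolding it is due to Hammersley and Welsh \cite{HW}. Both \cite{Ma14} and \cite{DGHM} use the fact that one unfolding can be reversed when the endpoint is known. Madras \cite{Ma95} slid lattice animals, trees and polygons into contact, and counted the ways of doing so by projection. Exchanging the tails of two paths is familiar from the enumeration of non-intersecting paths \cite{GV} and from the double-bridging moves used to simulate polymer melts \cite{KMT}. What we add is that the endpoint also reveals the translation used in the sliding, so that the entropy of this translation is gained in full.

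\subsection{Open problems}
Our exponents fall well short of the conjectured ones. In particular, we do not answer Questions~3 and~4 of \cite{DH}. These ask to show that the mean of $\norm{\gamma_n}^2$ is at least of order $n$, and that it is much larger than $n^{2/d}$. Two more modest problems are suggested by the proofs.

\medbreak
\noindent\textbf{Question 1.} Does the exponent of Theorem~\ref{thm:geom} hold at each fixed length? That is, is $\sup_x\PP_n(\gamma_n=x)\le n^{-1+1/d+o(1)}$?

\medbreak
\noindent\textbf{Question 2.} For $d=3$ and $d=4$, is $\norm{\gamma_n}\ge n^{1/d-o(1)}$ with high probability?

\section{Preliminaries}

\subsection{Notation and two classical facts}
The letters $c$ and $C$, when they carry no subscript, denote positive constants that depend only on $d$ and may change from line to line. The standard basis of $\R^d$ is $e_1,\dots,e_d$. The \emph{displacement} of a walk is $D(\gamma)=\gamma_{|\gamma|}-\gamma_0$, and $\gamma[i,j]$ denotes $(\gamma_i,\dots,\gamma_j)$. To \emph{concatenate} two walks, we translate the second so that it begins where the first ends.

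We also regard a walk as a polygonal curve. A \emph{point} of the walk is any point of this curve, while a \emph{vertex} is one of the $\gamma_i$. The only estimates on $c_n$ that we need are $c_{n+k}\le(2d)^kc_n$ and $c_n\ge\mu^n$.

\medbreak
\noindent\textbf{Loomis--Whitney inequality} \cite{LW}. \emph{If $A\subset\Z^k$ is finite and $k\ge2$, then one of the $k$ projections of $A$ obtained by deleting a coordinate has at least $|A|^{1-1/k}$ elements.}
\medbreak

We also use a form of the mountain climbing theorem.

\begin{lemma}\label{lem:mountain}
Let $\varphi,\psi:[0,1]\to\R$ be continuous, with $\psi(0)\le\varphi(s)\le\psi(1)$ for all $s$. Then $\{(s,t):\varphi(s)=\psi(t)\}$ has a compact connected subset that meets both $\{s=0\}$ and $\{s=1\}$.
\end{lemma}

\noindent\textbf{Proof.}
Browder's theorem \cite{Br} states that, for continuous $G:[0,1]^2\to[0,1]$, the set $\{(s,t):G(s,t)=t\}$ has a connected component meeting $\{s=0\}$ and $\{s=1\}$. Let $G(s,t)$ be the point of $[0,1]$ nearest to $t+\varphi(s)-\psi(t)$. By the hypothesis on $\psi(0)$ and $\psi(1)$, we have $G(s,t)=t$ precisely when $\varphi(s)=\psi(t)$. \qed

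\subsection{Exchanging tails}
Let $\alpha$ and $\beta$ be self-avoiding walks from the origin, possibly of length zero. The walks $\alpha$ and $\beta+v$ share a vertex if and only if $v$ lies in the finite set
$$
I(\alpha,\beta)=\big\{\alpha_s-\beta_t:\ 0\le s\le|\alpha|,\ 0\le t\le|\beta|\big\}\,.
$$
A \emph{contact} of $(\alpha,\beta)$ is a site $v\notin I(\alpha,\beta)$ that has a neighbour in $I(\alpha,\beta)$. For such $v$, the walks $\alpha$ and $\beta+v$ are disjoint, and some $\alpha_s$ is adjacent to some $\beta_t+v$. Take the lexicographically first such pair $(s,t)$ and set
\begin{align*}
X&=\big(\alpha_0,\dots,\alpha_s,\ \beta_t+v,\dots,\beta_{|\beta|}+v\big)\,,\\
Y&=\big(\beta_0+v,\dots,\beta_t+v,\ \alpha_s,\dots,\alpha_{|\alpha|}\big)\,.
\end{align*}
We call $(X,Y)$ the \emph{exchange} of $(\alpha,\beta,v)$.

\begin{lemma}\label{lem:exchange}
The exchange has the following properties.
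\begin{enumerate}
\item $X$ and $Y$ are self-avoiding, and $|X|+|Y|=|\alpha|+|\beta|+2$.
\item $D(X)=D(\beta)+v$ and $D(Y)=D(\alpha)-v$.
\item The triple $(\alpha,\beta,v)$ is determined by $D(\alpha)$ together with the walks $X$ and $Y$, each known only up to translation.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.}
Parts (1) and (2) are read off from the definition, since $\alpha$ and $\beta+v$ are disjoint. For (3), we first recover $v=D(\alpha)-D(Y)$. As $X$ begins at $0$ and $Y$ begins at $v$, we can then put both walks in their true positions. They have exactly two common vertices, $\alpha_s$ and $\beta_t+v$, and $\alpha_s$ is the one that $X$ visits first. Now $\alpha$ is obtained by following $X$ up to $\alpha_s$ and $Y$ thereafter. Similarly, $\beta+v$ follows $Y$ up to $\beta_t+v$ and $X$ thereafter. \qed

\subsection{The main elements of the proof}
Lemma~\ref{lem:exchange} turns a pair of walks, one with a prescribed endpoint, into many pairs of unconstrained walks. Theorem~\ref{thm:geom} will follow directly. At fixed length there is an obstacle: the exchange preserves only the total length of the pair, and we cannot compare $c_jc_{2n-j}$ with $c_n^2$ accurately enough.

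We therefore take both walks from a single $\gamma\in\SAW_n(x)$, by cutting it at a highest vertex. The two resulting legs hang from a common hyperplane, and we slide one of them along it. After the exchange, the two new walks still hang from this hyperplane, up to a bounded error. They can thus be unfolded into one walk of length $n+O(1)$.

If the legs run side by side, they may have few contacts near the hyperplane. To deal with this, we allow one leg to be rotated before it is slid.

\begin{definition}
A \emph{frame} is a pair $F=(\ell,g)$, where $\ell\in\R^d$ is a unit vector and $g$ is an orthogonal map preserving $\Z^d$, such that
$$
g\ell=\ell\qquad\text{and}\qquad\Id+g\text{ is invertible}.
$$
The \emph{height} of $u\in\R^d$ in this frame is $h(u)=\langle\ell,u\rangle$.
\end{definition}

Let $\gamma\in\SAW_n$, and let $\tau$ be any index at which $h(\gamma_\tau)$ is maximal. The \emph{legs} of $\gamma$ at $\tau$ are the walks
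\begin{equation}\label{eq:legs}
\alpha=\big(\gamma_{\tau-i}-\gamma_\tau\big)_{0\le i\le\tau}\,,\qquad
\beta=\big(g(\gamma_{\tau+i}-\gamma_\tau)\big)_{0\le i\le n-\tau}\,.
\end{equation}
Both begin at the origin and lie in $\{h\le0\}$, and together they determine $\gamma$. If $\gamma_n=x$, then
\begin{equation}\label{eq:constraint}
D(\beta)=g\big(D(\alpha)+x\big)\,.
\end{equation}
The nearly horizontal translations under which the legs collide form the set
$$
J=\big\{v\in I(\alpha,\beta):\ |h(v)|\le2\big\}\,.
$$

\begin{definition}
The \emph{shadow} $\Sh_F(\gamma)$ is the largest $N$ with the following property. For some such index $\tau$ and some unit vector $f\perp\ell$, there are $N$ elements of $J$ whose orthogonal projections onto $f^\perp$ are at mutual distances at least one.
\end{definition}

The vector $f$ is the direction of sliding, and the shadow counts the separate lines in this direction along which a collision occurs. The first element of the proof says that each line contributes to the gain.

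\begin{proposition}\label{prop:count}
For every frame $F$, every $n\ge1$ and every $x\in\Z^d$,
$$
\sum_{\gamma\in\SAW_n(x)}\Sh_F(\gamma)\le Cc_n\,.
$$
\end{proposition}

The second element is deterministic. Write $\rad(\gamma)=\max_i\norm{\gamma_i}$.

\begin{proposition}\label{prop:shadow}
Let $d\ge3$. For each $x\in\Z^d$, there is a set $\mathcal F_x$ of at most $C$ frames such that, for all $n\ge1$ and $\gamma\in\SAW_n(x)$,
$$
\max_{F\in\mathcal F_x}\Sh_F(\gamma)\ge c\,\max\bigg\{\rad(\gamma)\,,\ \Big(\frac n{\rad(\gamma)}\Big)^{\frac{d-2}{d-1}}\bigg\}\,.
$$
\end{proposition}

This is where $d\ge3$ is needed. In the plane there is only one horizontal direction, and the shadow is bounded.

\subsection{Deducing Theorem~\ref{thm:main}}
Let $\gamma\in\SAW_n(x)$. If $\rad(\gamma)\le n^\kappa$, then
$$
\Big(\frac n{\rad(\gamma)}\Big)^{\frac{d-2}{d-1}}\ge n^{(1-\kappa)\frac{d-2}{d-1}}=n^\kappa .
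$$
Moreover, $\rad(\gamma)\ge\norm x$. The right-hand side in Proposition~\ref{prop:shadow} is therefore always at least $c(n^\kappa+\norm x)$. By Proposition~\ref{prop:count},
$$
c\,\big(n^\kappa+\norm x\big)\,c_n(x)\le\sum_{F\in\mathcal F_x}\ \sum_{\gamma\in\SAW_n(x)}\Sh_F(\gamma)\le Cc_n\,,
$$
which is the theorem. \qed

\subsection{Structure of the paper}
We prove Proposition~\ref{prop:count} in Section~\ref{sec:count} and Proposition~\ref{prop:shadow} in Section~\ref{sec:shadow}. Theorem~\ref{thm:geom} and the two corollaries are derived in Section~\ref{sec:cor}.

\section{Sliding, exchanging and unfolding}\label{sec:count}

In this section we prove Proposition~\ref{prop:count}. Fix $F=(\ell,g)$, $n$ and $x$. Choose $e\in\{\pm e_1,\dots,\pm e_d\}$ with $h(e)\ge d^{-1/2}$. Set
$$
K=2+\sqrt d\,,\qquad m=\lfloor K\sqrt d\rfloor+1\,,
$$
so that $m\,h(e)>K$. The \emph{stem} is the straight walk made of $m$ steps equal to $-e$.

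For each $\gamma\in\SAW_n(x)$, fix $\tau$ and $f$ that realize $\Sh_F(\gamma)$, and let $\alpha,\beta$ be the legs \eqref{eq:legs}. Let $\alpha'$ be the concatenation of the stem and $\alpha$, and define $\beta'$ likewise. These walks begin at the origin. They are self-avoiding, because the legs lie in $\{h\le0\}$. A contact $v$ of $(\alpha',\beta')$ is called \emph{level} if $|h(v)|\le K$.

\begin{lemma}\label{lem:level}
There are at least $c\,\Sh_F(\gamma)$ level contacts.
\end{lemma}

\noindent\textbf{Proof.}
Let $w\in J$, and note that $J\subset I(\alpha',\beta')$. Consider the sites of $\Z^d$ that are centres of closed unit cubes meeting the half-line $w+[0,\infty)f$. They form an infinite connected subgraph of $\Z^d$, which contains $w$ and lies within distance $\sqrt d$ of the half-line. Since $I(\alpha',\beta')$ is finite, this subgraph contains a contact $v(w)$.

As $h(f)=0$, the contact $v(w)$ is level. Its projection onto $f^\perp$ is within distance $\sqrt d$ of that of $w$. When $w$ ranges over the points in the definition of the shadow, each value of $v(w)$ is therefore taken at most $C$ times. \qed

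\medbreak
Let $v$ be a level contact, and let $(X,Y)$ be the exchange of $(\alpha',\beta',v)$. Let $\widetilde X$ be the concatenation of a further stem and $X$, and define $\widetilde Y$ likewise.

\begin{lemma}\label{lem:hang}
The walks $\widetilde X$ and $\widetilde Y$ are self-avoiding. In each, the first vertex is strictly higher than all the others.
\end{lemma}

\noindent\textbf{Proof.}
We keep $X$ and $Y$ in their true positions. The added vertices are then $je$ and $v+je$ respectively, for $1\le j\le m$. The vertices of $X$ and $Y$ belong to $\alpha'\cup(\beta'+v)$.

First, $v\notin\Z e$. Indeed, if $v=ke$, then $|k|\le K/h(e)<m$, so that the stems of $\alpha'$ and $\beta'+v$ would meet. These two stems thus lie on distinct parallel lines.

The site $je$ has positive height, so it is not on $\alpha'$. It is not on the stem of $\beta'+v$, by the previous paragraph. The rest of $\beta'+v$ has height at most $K-m\,h(e)<0$. Hence $\widetilde X$ is self-avoiding.

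Similarly, $v+je$ has height greater than $h(v)$, so it is not on $\beta'+v$. It is not on the stem of $\alpha'$, and the rest of $\alpha'$ has height at most $-m\,h(e)<h(v)$. Hence $\widetilde Y$ is self-avoiding.

Finally, all heights on $\alpha'\cup(\beta'+v)$ are at most $\max\{0,h(v)\}$. This is smaller than both $h(me)$ and $h(v+me)$. \qed

\medbreak
\noindent\textbf{Proof of Proposition~\ref{prop:count}.}
Let $W=W(\gamma,v)$ be the concatenation of the time reversal of $\widetilde X$ with $-\widetilde Y$, translated to begin at the origin. Let $\theta=|\widetilde X|$ be the time at which the two parts meet. By Lemma~\ref{lem:hang}, the vertices before $W_\theta$ are strictly lower than it, and those after it are strictly higher. Thus $W\in\SAW_N$, where $N=n+4m+2$. We claim that each $W$ arises from at most $C$ pairs $(\gamma,v)$.

We first locate $\theta$. We have $W_\theta=-D(\widetilde X)$ and $W_N=-D(\widetilde X)-D(\widetilde Y)$. Lemma~\ref{lem:exchange}(2), the relation \eqref{eq:constraint} and the identity $h\circ g=h$ give
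$$
2h(W_\theta)-h(W_N)=h\big(D(Y)-D(X)\big)=-h(x)-2h(v)\,.
$$
So $h(W_\theta)$ lies in an interval of length $2K$ that is determined by $W$ and $x$. In addition, $W_\theta$ is higher than all earlier vertices, and the next step is $e$. If $\theta_1<\theta_2$ both have these last two properties, then
$$
h(W_{\theta_2})\ge h(W_{\theta_1+1})\ge h(W_{\theta_1})+d^{-1/2}.
$$
There are thus at most $2K\sqrt d+1$ possible values of $\theta$.

Given $W$ and $\theta$, we know $X$ and $Y$ up to translation. By Lemma~\ref{lem:exchange}(2) and \eqref{eq:constraint},
$$
D(X)+D(Y)=D(\alpha')+D(\beta')=(\Id+g)D(\alpha)+gx-2me\,.
$$
Since $\Id+g$ is invertible, this determines $D(\alpha)$, and so $D(\alpha')$. Lemma~\ref{lem:exchange}(3) now recovers $(\alpha',\beta',v)$, and hence $(\gamma,v)$. This proves the claim.

By Lemma~\ref{lem:level} and the claim,
$$
c\sum_{\gamma\in\SAW_n(x)}\Sh_F(\gamma)\le C\,c_{n+4m+2}\le C(2d)^{4m+2}c_n\,.
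$$
The integer $m$ depends only on $d$, so the proposition follows. \qed

\section{Every walk has a large shadow}\label{sec:shadow}

In this section $d\ge3$, and we prove Proposition~\ref{prop:shadow}. The set $\mathcal F_x$ consists of frames of two kinds.
\begin{itemize}
\item Fix a unit vector $\ell_0$ orthogonal to $x$. The \emph{transverse frames} are $(\ell_0,\Id)$ and $(-\ell_0,\Id)$.
\item Let $u_1,u_2,u_3\in\{\pm e_1,\dots,\pm e_d\}$ be mutually orthogonal, and put $\ell=(u_1+u_2+u_3)/\sqrt3$. Let $\rho$ permute $u_1,u_2,u_3$ cyclically and fix their orthogonal complement. The \emph{diagonal frames} are all the resulting pairs $(\ell,\Id)$ and $(\ell,\rho)$.
\end{itemize}
As $\rho$ has order three, $-1$ is not one of its eigenvalues, so these pairs are indeed frames.

Our lower bounds on the shadow come from the next lemma.

\begin{lemma}\label{lem:size}
Let $\alpha,\beta$ be legs of $\gamma$ in a frame $F=(\ell,g)$, and let $J$ be the associated set.
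\begin{enumerate}
\item $\Sh_F(\gamma)\ge c|J|^{(d-2)/(d-1)}$.
\item Let $\Lambda$ be a compact set of differences $a-b$, where $a$ and $b$ are points of $\alpha$ and $\beta$ with equal heights. Let $\xi\perp\ell$ be a unit vector. If $\{\langle\xi,w\rangle:w\in\Lambda\}$ has Lebesgue measure at least $L$, then $\Sh_F(\gamma)\ge L/4$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.}
(1) Let $f_1,\dots,f_{d-1}$ be an orthonormal basis of $\ell^\perp$. The map $v\mapsto(\lfloor\langle f_i,v\rangle\rfloor)_{i<d}$ from $J$ to $\Z^{d-1}$ is at most $C$-to-one, because $|h|\le2$ on $J$. By the Loomis--Whitney inequality, deleting a suitable coordinate $i$ from its image leaves at least $c|J|^{(d-2)/(d-1)}$ elements of $\Z^{d-2}$. A fraction $2^{-(d-2)}$ or more of these are congruent modulo two. Corresponding elements of $J$ have projections onto $f_i^\perp$ at mutual distances at least one.

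(2) Replacing $a$ and $b$ by nearest vertices, we see that each point of $\Lambda$ is within distance one of $J$. Take a maximal subset of $\{\langle\xi,v\rangle:v\in J\}$ with mutual distances at least one. The intervals of radius two about its elements cover $\{\langle\xi,w\rangle:w\in\Lambda\}$, so it has at least $L/4$ elements. Since $d\ge3$, there is a unit vector $f$ orthogonal to both $\ell$ and $\xi$. Projection onto $f^\perp$ does not alter $\langle\xi,\cdot\rangle$, and the bound follows. \qed

\medbreak
Fix $\gamma\in\SAW_n(x)$, and write $R=\rad(\gamma)\ge1$.

\begin{lemma}\label{lem:transverse}
The larger of the two shadows of $\gamma$ in the transverse frames is at least
$$
\max\Big\{\norm x/8\,,\ c\,(n/R)^{\frac{d-2}{d-1}}\Big\}\,.
$$
\end{lemma}

\noindent\textbf{Proof.}
Let $h=\langle\ell_0,\cdot\rangle$, so that $h(x)=0$. Suppose first that $h$ is constant on $\gamma$, and take $\tau=n$. Then $\beta$ is a single vertex and $\alpha$ is the reversal of $\gamma-x$. Both bounds follow from Lemma~\ref{lem:size}, with $|J|=n+1$, with $\Lambda$ the curve $\alpha$, and with $\xi=x/\norm x$ if $x\ne0$.

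Now suppose that $h$ is not constant on $\gamma$. After replacing $\ell_0$ by $-\ell_0$ if necessary, we can find $i<j$ such that $\gamma_i$ is a lowest vertex, $\gamma_j$ is a highest vertex, and no vertex visited in between is lowest or highest. Put $\sigma=\gamma[i,j]$. We use two ways of forming legs.
\begin{itemize}
\item[(a)] In the frame $(-\ell_0,\Id)$, take $\tau=i$. Then $\gamma[0,i]$ and $\sigma$ lie in different legs.
\item[(b)] In the frame $(\ell_0,\Id)$, take $\tau=j$. Then $\sigma$ and $\gamma[j,n]$ lie in different legs.
\end{itemize}
Let $\omega$ be the curve that follows $\gamma$ backwards from $\gamma_i$ to $0$, and then follows $\gamma-x$ backwards from $\gamma_n-x=0$ to $\gamma_j-x$. Since $h(x)=0$, each of $\sigma$ and $\omega$ runs from the minimal height of $\gamma$ to its maximal height, and stays between the two.

\smallskip
\emph{The first bound.} Assume that $x\ne0$. Parametrize $\omega$ and $\sigma$ by $[0,1]$, and apply Lemma~\ref{lem:mountain} with $\varphi=h\circ\omega$ and $\psi=h\circ\sigma$. The curve $\sigma$ attains its extreme heights only at its ends, so the resulting connected set contains $(0,0)$ and $(1,1)$. At these two points, $\sigma(t)-\omega(s)$ equals $0$ and $x$ respectively. Its component along $\xi=x/\norm x$ therefore takes every value in $[0,\norm x]$.

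Each of the vectors $\sigma(t)-\omega(s)$ is of one of two types. It is either the difference of a point of $\sigma$ and a point of $\gamma[0,i]$, or $x$ plus the difference of a point of $\sigma$ and a point of $\gamma[j,n]$. In both cases the two points have equal heights. For one of the two types, the components along $\xi$ form a set of measure at least $\norm x/2$. Lemma~\ref{lem:size}(2), applied to (a) or to (b), gives a shadow of at least $\norm x/8$.

\smallskip
\emph{The second bound.} All heights on $\gamma$ lie in $[-R,R]$, which is covered by at most $3R$ intervals of length one. Hence one of the three pieces $\gamma[0,i]$, $\sigma$ and $\gamma[j,n]$ has a set $A$ of at least $n/(9R)$ vertices whose heights lie in one such interval. Fix $a\in A$.

If $A$ is taken from $\gamma[0,i]$ or from $\gamma[j,n]$, choose a vertex $b$ of $\sigma$ with $|h(b)-h(a)|\le1/2$. If $A$ is taken from $\sigma$, choose such a vertex $b$ in $\gamma[0,i]\cup\gamma[j,n]$. These choices are possible because $\sigma$ and $\omega$ pass through all heights of $\gamma$. For the legs in (a) or those in (b), the set $J$ then contains $A-b$ or $b-A$. Lemma~\ref{lem:size}(1) completes the proof. \qed

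\medbreak
It remains to treat walks that go much further from the origin than their endpoint. Let $M=\max_i\norm{\gamma_i}_\infty$, so that $M\ge R/\sqrt d$.

\begin{lemma}\label{lem:diagonal}
If $\norm x\le M/10$, then $\Sh_F(\gamma)\ge cM$ for some diagonal frame $F$.
\end{lemma}

\noindent\textbf{Proof.}
The family of diagonal frames is invariant under the symmetries of the lattice. We may therefore assume that $\gamma$ has a vertex $p$ whose third coordinate is $M$. Let $P$ be the orthogonal projection onto $E=\operatorname{span}(e_1,e_2,e_3)$. Follow the curve $\gamma$ backwards from $p$ until the first point $q$ with $\norm{P(q-p)}=M/10$, and call this arc $\eta$. Such a point exists, because $\gamma$ begins at the origin.

\smallskip
\emph{Choice of the height.} The two vectors $(e_3\pm(e_1+e_2))/\sqrt3$ have sum $2e_3/\sqrt3$, so one of them, $\ell'$, satisfies $\langle\ell',p\rangle\ge M/\sqrt3$. The same is true of one of the vectors $(e_3\pm(e_1-e_2))/\sqrt3$, which we call $\ell''$. For a unit vector $\ell\in E$, let $Q_\ell$ be the orthogonal projection onto the plane $E\cap\ell^\perp$. Since $\langle\ell',\ell''\rangle=1/3$, we have
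$$
\norm{Q_{\ell'}u}+\norm{Q_{\ell''}u}\ge c\norm{Pu}\qquad\text{for all }u\in\R^d .
$$
Choose $\ell\in\{\ell',\ell''\}$ with $\norm{Q_\ell(q-p)}\ge cM$. Write $Q=Q_\ell$ and $h=\langle\ell,\cdot\rangle$, and let $(\ell,\rho)$ be a diagonal frame with $\rho\ne\Id$. Everywhere on $\eta$,
\begin{equation}\label{eq:high}
h\ge\frac M{\sqrt3}-\frac M{10}>\frac M{10}\ge\max\{h(0),h(x)\}\,.
\end{equation}

\smallskip
\emph{Matching the two halves.} Let $\gamma_\tau$ be a highest vertex. Cutting $\eta$ at $\gamma_\tau$ if necessary, we obtain an arc $\eta'$ that lies in one of the halves $\gamma[0,\tau]$ and $\gamma[\tau,n]$, and whose endpoints have images under $Q$ at distance at least $cM$. The other half joins $0$ or $x$ to $\gamma_\tau$. By \eqref{eq:high}, Lemma~\ref{lem:mountain} applies with $\varphi$ the height along $\eta'$ and $\psi$ the height along this other half.

We obtain a compact connected set $\mathcal C$ of pairs $(a,b)$, where $a$ is a point of $\gamma[0,\tau]$, $b$ is a point of $\gamma[\tau,n]$, and $h(a)=h(b)$. It contains pairs $(a,b)$ and $(a',b')$ for which the vectors $U=Q(a-a')$ and $V=Q(b-b')$ satisfy
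$$
\max\{\norm U,\norm V\}\ge cM\,.
$$

\smallskip
\emph{Choice of the rotation.} For $g\in\{\Id,\rho\}$, the set
$$
\Lambda_g=\big\{(a-\gamma_\tau)-g(b-\gamma_\tau):\ (a,b)\in\mathcal C\big\}\subset\ell^\perp
$$
is compact and connected. It consists of differences of points of the two legs in the frame $(\ell,g)$. As $Q$ commutes with $g$, its diameter is at least $\norm{U-gV}$. On the range of $Q$, the map $\rho$ is a rotation by $2\pi/3$. Using $\norm{U-\rho V}=\norm{\rho^{-1}U-V}$ and the triangle inequality, we find that
\begin{align*}
\norm{U-V}+\norm{U-\rho V}&\ge\max\big\{\norm{U-\rho^{-1}U},\norm{V-\rho V}\big\}\\
&=\sqrt3\,\max\{\norm U,\norm V\}\,.
\end{align*}
So one of the two sets $\Lambda_g$ has diameter at least $cM$. Being connected, it projects onto an interval of that length in the direction $\xi$ of a diameter. Lemma~\ref{lem:size}(2) now gives the result. \qed

\medbreak
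\noindent\textbf{Proof of Proposition~\ref{prop:shadow}.}
Lemma~\ref{lem:transverse} provides a shadow of at least $c(n/R)^{(d-2)/(d-1)}$. If $\norm x>M/10$, it also provides a shadow of at least $M/80\ge cR$. If $\norm x\le M/10$, Lemma~\ref{lem:diagonal} provides a shadow of at least $cR$. \qed

\section{Deriving Theorem~\ref{thm:geom} and the corollaries}\label{sec:cor}

Corollary~\ref{cor:main} follows from Theorem~\ref{thm:main}, since a ball of radius $r\ge1$ contains at most $(3r)^d$ sites.

\medbreak
\noindent\textbf{Proof of Theorem~\ref{thm:geom}.}
Let $\alpha\in\SAW_n(x)$, and let $\beta$ be any self-avoiding walk from the origin. The set $I(\alpha,\beta)$ contains the $n+1$ vertices of $\alpha$. By the Loomis--Whitney inequality, it meets at least $(n+1)^{1-1/d}$ distinct lines parallel to some coordinate axis. Each of these lines contains a contact.

By Lemma~\ref{lem:exchange}, the exchange is injective on triples $(\alpha,\beta,v)$ with $D(\alpha)=x$, even when $X$ and $Y$ are each translated to begin at the origin. It increases the total length by two. Summing $z^{|\alpha|+|\beta|}$ over these triples gives
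$$
\chi(z)\sum_{n\ge0}(n+1)^{1-1/d}c_n(x)z^n\le z^{-2}\chi(z)^2 ,
$$
and we divide by $\chi(z)<\infty$. \qed

\medbreak
\noindent\textbf{Proof of Corollary~\ref{cor:geom}.}
Sum Theorem~\ref{thm:geom} over all $x$ with $\norm x\le2^{(k+1)a}$. For $k\ge0$, this yields
$$
\QQ_z\Big(2^k\le|\gamma|<2^{k+1},\ \norm{\gamma_{|\gamma|}}\le|\gamma|^a\Big)\le Cz^{-2}\,2^{-k(1-1/d-ad)} .
$$
As $ad<1-1/d$, the sum of these bounds over $k\ge k_0$ tends to zero as $k_0\to\infty$, uniformly in $z\ge1/(2\mu)$. For fixed $k_0$, the probability $\QQ_z(|\gamma|<2^{k_0})$ tends to zero as $z\nearrow1/\mu$, because $\chi(z)\ge(1-\mu z)^{-1}$. \qed

\end{document}
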